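# Hölder stability and failure of linear response for the Liouville entropy in nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the Liouville entropy of the geodesic flow depends on a metric of nonpositive curvature. On closed manifolds with $-1\le K\le 0$, we prove that it is Hölder continuous with respect to the $C^0$ distance between metrics, with a universal exponent and a constant that depends only on the dimension. We also show that the differentiability theorems known in negative curvature do not extend to this setting. Along smooth families of nonpositively curved surfaces, the entropy can fail to be differentiable, and it can fail to be Lipschitz.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$ with sectional curvature $K\le0$. Its *Liouville entropy* $h(g)$ is the entropy of the geodesic flow $\varphi_t$ on the unit tangent bundle $SM$ with respect to the Liouville probability measure $m$. By Pesin's formula [Pe, FM, BW],

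$$h(g)=\int_{SM}\operatorname{tr}U\,dm. \tag{1.1}$$

Here $U(v)\ge0$ is the shape operator of the unstable horosphere of $v$, which solves the Riccati equation $U'+U^2+R(\cdot,v)v=0$ along orbits. We are concerned with the response of $h(g)$ to a perturbation of $g$.

In negative curvature the flow is Anosov, and $h$ is differentiable along smooth families of metrics. This is due to Knieper and Weiss [KW] for surfaces and to Contreras [Co] in general; see also [KKPW]. Formulas for the derivatives were used by Flaminio [Fl] to study entropy rigidity, and by Butt, Erchenko, Humbert and Mitsutani [BEHM] to study the entropy along the Ricci flow. These results rely on uniform hyperbolicity and on control of derivatives of the curvature.

In nonpositive curvature the flow can be intermittent, since a geodesic may spend a long time in an almost flat region. For intermittent interval maps, linear response survives the loss of uniform expansion [BT, Ko, Le]. For geodesic flows, continuity of $h$ in the $C^2$ topology follows from (1.1). To our knowledge, it was not known whether $h$ remains differentiable, or even Hölder continuous. Nor are we aware of an estimate in terms of the $C^0$ distance, even in pinched negative curvature. The topological entropy does satisfy such an estimate, because it equals the volume growth rate of the universal cover [Ma].

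### Notation and conventions

All metrics are $C^\infty$. Constants $C$ may change from line to line. In Sections 2–4 and Appendix A they depend only on $n$, and on the rank or order of differentiation of the tensors involved. Elsewhere they may depend on the fixed surface.

- $\gamma_v$ is the geodesic with initial velocity $v\in TM$.
- $\mathrm{Rm}$ is the covariant curvature tensor.
- Tensors along a geodesic are identified by parallel transport.
- On a surface, $u=U$ is a scalar, and $u^-(v)=u(-v)$.

### 1.1. Setting and main results

We call two metrics *$\varepsilon$-close* if $e^{-\varepsilon}g\le g'\le e^{\varepsilon}g$.

**Theorem 1.1 (Hölder stability).** *Let $g,g'$ be metrics on a closed $n$-manifold, both with $-1\le K\le0$. If they are $\varepsilon$-close, where $0<\varepsilon\le\frac12$, then*

$$|h(g)-h(g')|\le C(n)\,\varepsilon^{1/30}\log(1/\varepsilon).$$

**Theorem 1.2 (Failure of linear response).** *Every closed orientable surface of genus at least two carries $C^\infty$ families of nonpositively curved metrics of the following two kinds.*

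(i) *A family $g_\varepsilon$, $|\varepsilon|\le\varepsilon_0$, such that*
$$\liminf_{\varepsilon\to0}\frac{h(g_\varepsilon)+h(g_{-\varepsilon})-2h(g_0)}{|\varepsilon|}>0.$$
*In particular, $h(g_\varepsilon)$ is not differentiable at the interior parameter $\varepsilon=0$.*

(ii) *A family $g_\varepsilon$, $0\le\varepsilon\le\varepsilon_0$, such that*
$$\liminf_{\varepsilon\downarrow0}\frac{h(g_\varepsilon)-h(g_0)}{\varepsilon\log(1/\varepsilon)}>0.$$
*In particular, $h$ is not locally Lipschitz in any $C^k$ norm.*

**Remark 1.3.** Theorem 1.1 assumes nothing about the rank, diameter, injectivity radius or derivatives of the curvature. Noncollapsed Gromov–Hausdorff convergence of closed manifolds with bounded curvature implies bi-Lipschitz convergence, by the Cheeger–Gromov theorem. So the entropies converge along every such sequence with $-1\le K\le 0$.

**Remark 1.4.** The lower curvature bound is necessary. In Appendix C we show that every closed hyperbolic surface is a $C^0$ limit of nonpositively curved metrics whose entropies tend to zero. On the other hand, we do not determine the optimal exponent, and we do not expect it to be $1/30$.

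The proofs have three main ingredients.

1. We replace $h$ by an average of Jacobians at a time $T$ that is a power of $1/\varepsilon$. Such truncations are used for intermittent maps in [BT, Le]. We differentiate while keeping both endpoints of each geodesic fixed, which makes the loss polynomial in $T$ instead of exponential.
2. We smooth both metrics by the Ricci flow. The pointwise bound on the response at time $s$ has order $1/s$, which is not integrable. We gain a power of $s$ from an elementary form of velocity averaging; compare [GLPS].
3. For Theorem 1.2 we deform a flat cylinder and use the Clairaut integral, as is customary for surfaces of revolution (see [LMM]). A lower bound for the entropy, in the spirit of the variational principle for positive matrices [AGD], separates the cylinder from the rest of the dynamics.

### Organization of the paper

Section 2 introduces the finite time entropy $H_T$ and the averaging bound. Section 3 estimates the derivative of $H_T$, and Section 4 proves Theorem 1.1. Section 5 contains two lemmas on surfaces, and Section 6 proves Theorem 1.2. Appendices A and B contain the proofs of Lemmas 4.1 and 6.1. Appendix C justifies Remark 1.4.

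## 2. Loss of memory and averaging bounds

For $v\in TM$, let $\mathsf R(t)$ be the $n\times n$ matrix of $R(\cdot,\dot\gamma_v)\dot\gamma_v$ in a parallel orthonormal frame. Solve $A''+\mathsf RA=0$ with $A(0)=0$ and $A'(0)=I$, and put

$$j_T(v)=\det(A(T)/T).$$

This is the Jacobian of the exponential map at $Tv$.

Fix a smooth function $\chi\ge0$ with compact support in $(\frac12,2)$ such that $\int_{\mathbb R^n}|v|\chi(|v|)\,dv=1$. Let $\mathcal L$ be the Liouville measure on $TM$. The measure $\nu=\chi(|v|)\mathcal L/\operatorname{vol}M$ is invariant under the geodesic flow. For $T\ge1$, define

$$H_T(g)=\frac1T\int\log j_T\,d\nu,$$

provided that geodesics of length $2T$ have no conjugate points.

### 2.1. Loss of memory

**Lemma 2.1.** *If $-1\le K\le0$, then $|H_T(g)-h(g)|\le CT^{-1}\log(2T)$.*

*Proof.* Let $|v|=1$, and let $S_t$ be the restriction of $A'A^{-1}(t)$ to the normal space of $\gamma_v$. We claim that

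$$U(\varphi_tv)\le S_t\le U(\varphi_tv)+t^{-1}I. \tag{2.1}$$

Indeed, $\langle S_tw,w\rangle$ is the minimum of the index form over normal fields $Y$ on $[0,t]$ with $Y(0)=0$ and $Y(t)=w$. Solve $D'=UD$ with $D(t)=I$, and write $Y=Dy$. By the Riccati equation, the index form equals

$$\langle U(\varphi_tv)w,w\rangle+\int_0^t|Dy'|^2.$$

This gives the lower bound. Since $U\ge0$, we have $\|D\|\le1$ on $[0,t]$, and the choice $y(\tau)=\tau w/t$ gives the upper bound.

Now $\partial_t\log j_t=\operatorname{tr}S_t-(n-1)/t$. By comparison, $\log j_{1/2}$ and $U$ are bounded. Hence (1.1), (2.1) and the invariance of $m$ give

$$\int\log j_t\,dm=t\,h(g)+O(\log(2+t)),\qquad t\ge\tfrac12.$$

It remains to use $j_T(v)=j_{T|v|}(v/|v|)$ and integrate over $|v|$. ∎

### 2.2. Averaging along geodesics

For a tensor field $F$ on $M$, set

$$N_F(v)=\sup_a\Big|\int_0^T\langle a(t),\nabla F(\gamma_v(t))\rangle\,dt\Big|.$$

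The supremum is over tensor fields $a$ along $\gamma_v$ with $|a|\le1$ and $|a'|\le1$.

**Lemma 2.2.** *Suppose that $|K|\le2$, $0<r\le\frac12$, $|F|\le1$ and $|\nabla F|\le1/r$. Then*

$$\int N_F\,d\nu\le CT\,r^{-2/3}\log^{1/2}(1/r).$$

*Proof.* Write $I_b(v)=\int_0^b\nabla F(\gamma_v(t))\,dt$.

**Step 1: averaging over one fibre.** We show that

$$\Big|\int_{S_xM}I_b(v)\,dv\Big|\le C\log(1/r),\qquad 0\le b\le2r^{1/3}. \tag{2.2}$$

For $y\in T_xM$, let $\tilde F(y)$ be $F(\exp_xy)$, transported radially back to $x$. By the Jacobi equation, $d\exp_x$ at $y$ differs from parallel transport by $O(|y|^2)$. The connection coefficients of a radially parallel frame are $O(|y|)$. Consequently, for $|v|=1$,

$$\nabla F(\gamma_v(t))=\partial\tilde F(tv)+O(t^2/r+t).$$

The error term has bounded integral over $[0,b]$.

Put $\mu_i(t)=\int_{S_xM}\tilde F(tv)v_i\,dv$, so that $|\mu_i(t)|\le C\min(1,t/r)$. The divergence theorem gives $\int_{|y|<t}\partial_i\tilde F=t^{n-1}\mu_i(t)$. Differentiating in $t$,

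$$\int_{S_xM}\partial_i\tilde F(tv)\,dv=\mu_i'(t)+(n-1)\mu_i(t)/t.$$

Integration over $[0,b]$ proves (2.2).

**Step 2: the second moment.** We have

$$|I_b(v)|^2=2\int_0^b\langle\nabla F(\gamma_v(t)),I_{b-t}(\varphi_tv)\rangle\,dt.$$

Integrate against $m$ and replace $\varphi_tv$ by $v$. The first factor then depends only on the base point, so (2.2) yields

$$\int|I_b|^2\,dm\le Cb\,r^{-1}\log(1/r).$$

By rescaling the speed, the same bound holds with $\nu$ in place of $m$ when $b\le r^{1/3}$.

**Step 3: subdivision.** Divide $[0,T]$ into intervals of equal length $b\in[\frac12r^{1/3},r^{1/3}]$. Freezing $a$ on each interval gives

$$N_F(v)\le\sum_{0\le k<T/b}|I_b(\varphi_{kb}v)|+Tb/r.$$

The lemma follows from Step 2, the Cauchy–Schwarz inequality and the invariance of $\nu$. ∎

## 3. Regularity properties of $H_T(g)$

**Proposition 3.1.** *Let $0<r\le\frac12$ and $1\le T\le r^{-2/3}$. Let $g_s$ be a smooth path of metrics, and put $\eta=\partial_sg_s$. Suppose that, at a given value of $s$,*

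$$-2\le K\le T^{-2},\qquad|\nabla\mathrm{Rm}|\le Cr^{-1},\qquad|\nabla^k\eta|\le Cr^{-k}\quad(k=0,1,2). \tag{3.1}$$

*Then, at that value,*

$$\Big|\frac d{ds}H_T(g_s)\Big|\le CT^4r^{-5/3}\log^{1/2}(1/r).$$

*Proof.* Geodesics of length $2T<\pi T$ have no conjugate points. By Rauch's comparison theorem, $|\log j_T|\le CT$ for $|v|\le2$.

**Step 1: differentiation with fixed endpoints.** The map $E_s(v)=(\gamma_v(0),\gamma_v(T))$ is a local diffeomorphism from $\{|v|<2\}$ to $M\times M$. Define a vector field $\xi$ by $\partial_sE_s+dE_s(\xi)=0$. Then $\mathcal D=\partial_s+\xi$ is differentiation in $s$ with both endpoints fixed.

Since $E_s^*(\mathrm{vol}\otimes\mathrm{vol})=T^nj_T\,\mathcal L$, every smooth $\Psi_s$ with compact support in $\{|v|<2\}$ satisfies

$$\frac d{ds}\int\Psi\,d\mathcal L=\int\Big[\mathcal D\Psi+\Psi\Big(\tfrac12\operatorname{tr}\eta(\gamma_v(0))+\tfrac12\operatorname{tr}\eta(\gamma_v(T))-\mathcal D\log j_T\Big)\Big]d\mathcal L.$$

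Let $Z(t)$ be the variation field of $\gamma=\gamma_v$ with fixed endpoints. Then $|\mathcal D\chi(|v|)|\le C(1+|Z'(0)|)$. Taking $\Psi=\chi\log j_T/(T\operatorname{vol}M)$, we obtain

$$\Big|\frac d{ds}H_T\Big|\le C\int\big(1+|Z'(0)|+|\mathcal D\log j_T|\big)\,d\nu. \tag{3.2}$$

**Step 2: the Green matrix.** Let $\mathsf G(t,t')$ be the Green matrix of $\mathsf L=-\partial_t^2-\mathsf R$ on $[0,T]$, with Dirichlet conditions. Since $\mathsf R\le4T^{-2}$, the Poincaré inequality gives

$$\int\langle\mathsf LY,Y\rangle\ge(1-4\pi^{-2})\int|Y'|^2\ge\tfrac12\int|Y'|^2.$$

Together with $|Y(t)|^2\le T\int|Y'|^2$, this implies $\|\mathsf G\|\le2T$.

Moreover, $\partial_t^2\mathsf G=-\mathsf R\mathsf G-\delta_{t'}I$. So both the mean and the oscillation of $\partial_t\mathsf G$ on any unit interval are $O(T)$. By symmetry of $\mathsf G$, we conclude that

$$\|\mathsf G(t,t)\|+\big\|\tfrac d{dt}\mathsf G(t,t)\big\|\le CT. \tag{3.3}$$

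**Step 3: variation of the geodesic and its frame.** Let $\dot\Gamma$ be the derivative in $s$ of the Levi-Civita connection, so $|\dot\Gamma|\le C/r$. Differentiating the geodesic equation gives $\mathsf LZ=\dot\Gamma(\dot\gamma,\dot\gamma)$, with $Z(0)=Z(T)=0$. Step 2 bounds $Z$, and the equation then bounds $Z''$. Hence

$$|Z|+|Z'|\le CT^2/r. \tag{3.4}$$

Choose $g_s$-parallel orthonormal frames $e_i$ along the varying geodesics, with $|\nabla_se_i|\le C$ at $t=0$. Differentiating the equation of parallel transport gives

$$\nabla_t\nabla_se_i=R(\dot\gamma,Z)e_i-\dot\Gamma(\dot\gamma,e_i).$$

Therefore $|\nabla_se_i|\le CT^3/r$. Since $\nabla_s\dot\gamma=Z'$, it follows that

$$\mathcal D\mathsf R_{ij}=(\partial_s\mathrm{Rm}+\nabla_Z\mathrm{Rm})(e_i,\dot\gamma,\dot\gamma,e_j)+O(T^3/r). \tag{3.5}$$

Up to a bounded term, the components of $\partial_s\mathrm{Rm}$ are fixed linear combinations of those of $\nabla^2\eta$.

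**Step 4: variation of the Jacobian.** Variation of constants in $A''+\mathsf RA=0$ gives

$$\mathcal D\log j_T=-\int_0^T\operatorname{tr}\big(\mathsf G(t,t)\,\mathcal D\mathsf R(t)\big)\,dt.$$

By (3.3)–(3.5),

$$|\mathcal D\log j_T|\le\frac Cr\big(T\,N_{r\nabla\eta}+T^3N_{\mathrm{Rm}}+T^5\big).$$

By (3.1), Lemma 2.2 applies to constant multiples of $r\nabla\eta$ and $\mathrm{Rm}$. Also $T^5/r\le T^4r^{-5/3}$. Substitution in (3.2) completes the proof. ∎

## 4. Proof of Theorem 1.1

We use the following smoothing theorem. If $g$ is a metric on a closed $n$-manifold with $|K|\le1$, then the Ricci flow $\partial_sg_s=-2\operatorname{Ric}(g_s)$ starting from $g$ exists for $0\le s\le s_0(n)$. The metric $g_s$ is $Cs$-close to $g$, and

$$|\nabla^k\mathrm{Rm}(g_s)|\le C_ks^{-k/2},\qquad\min K_g-Cs\le K_{g_s}\le\max K_g+Cs. \tag{4.1}$$

The existence statement and derivative bounds are in [BMR, Sh]. The bounds on $K_{g_s}$ are due to Rong [Ro]; see also [Kap].

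Since $0\le h\le n-1$, we may assume that $\varepsilon$ is small in terms of $n$. Let $g_s$ and $g'_s$ be the Ricci flows of $g$ and $g'$. The next lemma, proved in Appendix A, joins them at time $\varepsilon$.

**Lemma 4.1.** *There is a smooth path $\bar g_s$, $0\le s\le\varepsilon$, from $g_\varepsilon$ to a metric isometric to $g'_\varepsilon$, along which*

$$-2\le K\le C\varepsilon,\qquad|\nabla\mathrm{Rm}|\le C\varepsilon^{-1/2},\qquad|\nabla^k\partial_s\bar g_s|\le C\varepsilon^{-k/2}\quad(k=0,1,2).$$

Take $T=\varepsilon^{-1/30}$, so that $C\varepsilon\le T^{-2}$ and $T\le\varepsilon^{-1/3}$. By (4.1), Proposition 3.1 applies to both Ricci flows for $0<s\le\varepsilon$, with $r=\sqrt s$. It applies to $\bar g_s$ with $r=\sqrt\varepsilon$. As $H_T$ is an isometry invariant, integration along the three paths gives

$$|H_T(g)-H_T(g')|\le CT^4\int_0^\varepsilon s^{-5/6}\log^{1/2}(1/s)\,ds\le C\varepsilon^{1/30}\log^{1/2}(1/\varepsilon).$$

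By Lemma 2.1, replacing $H_T$ by $h$ at $g$ and $g'$ costs at most $C\varepsilon^{1/30}\log(1/\varepsilon)$. This proves Theorem 1.1. ∎

## 5. About horocycles and entropy on surfaces

In this section $M$ is a closed surface, and $k=-K$ satisfies $0\le k\le\Lambda^2$ with $\Lambda>0$. The function $u$ is continuous, because the convergence in (2.1) is uniform. It satisfies $0\le u\le\Lambda$ and $u'=k-u^2$. In particular, $u>0$ wherever $k>0$.

Hölder estimates for $u$ were studied in [GW]. We need an estimate in a Sobolev norm.

**Lemma 5.1.** *If $|\nabla k|\le Ck^{4/5}$, then $u\in H^1_{\rm loc}(\{u>0\})$.*

*Proof.* Solve $w'=k-w^2$ along $\gamma_v$ with $w(-T)=\Lambda$, and put $u_T(v)=w(0)$. Then $w>0$ and $u\le w\le\Lambda$. Since $(w-u)'\le-(w-u)^2$, the smooth functions $u_T$ converge uniformly to $u$.

The Jacobi field $J(t)=\exp(-\int_t^0w)$ is convex and increasing on $[-T,0]$. Hence $\int_t^0J^{-2}\le1/(J(t)J'(t))$. Every scalar Jacobi field is a combination of $J$ and $J\int_t^0J^{-2}$. So the variation field of $\gamma_v$ generated by a unit vector tangent to $SM$ has length at most $C/(wJ)$. Differentiating the Riccati equation therefore gives

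$$|\nabla u_T(v)|\le C\int_{-T}^0\frac{J\,|\nabla k|}{w}\,dt\le C\int_{-T}^0J\,(kw^{-3/2}+w)\,dt.$$

Here we used $k^{4/5}\le kw^{-1/2}+w^2$.

We have $\int Jw\le1$. Substituting $k=w'+w^2$, integrating by parts and applying the Cauchy–Schwarz inequality, we get

$$\int Jkw^{-3/2}\le2\Lambda^{-1/2}+3\int Jw^{1/2}\le C+3\Big(\int J\Big)^{1/2}.$$

As $w\ge u$, the invariance of $m$ now gives

$$\int u\,|\nabla u_T|^2\,dm\le C+C\int_{SM}\int_0^\infty u(\varphi_tv)\exp\Big(-\int_0^tu(\varphi_\tau v)\,d\tau\Big)dt\,dm.$$

The inner integral is at most $1$. The resulting bound is uniform in $T$, which proves the lemma. ∎

For a $2\times2$ matrix $N$ with positive entries and $p,p'\in(0,1)$, define

$$\Phi(N,p,p')=\min_{z>0}\big[(1-p')\log(N_{11}+N_{12}z)+p'\log(N_{21}+N_{22}z)-p\log z\big]. \tag{5.1}$$

As a function of $\log z$, the bracket is proper and has positive second derivative. Thus $\Phi$ is smooth. We record two further properties.

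- For $\lambda>0$, we have $\Phi(\lambda N,p,p')=\log\lambda+\Phi(N,p,p')$.
- If $N$ has rank one, then $\Phi(N,p,p')$ is a function of $p$ plus a function of $p'$.

Let $\Gamma\subset\{k>0\}$ be a finite union of disjoint simple closed curves that is met by almost every geodesic. Let $\Sigma$ be the set of unit vectors based on $\Gamma$, and $P$ the first return map to $\Sigma$. Let $\mu$ be the $P$-invariant flux of the unnormalized Liouville measure. Finally, let $N(v)$ be the matrix that propagates scalar Jacobi data $(Y,Y')$ from $v$ to $Pv$. Its entries are positive.

**Lemma 5.2.** *For every continuous $p:\Sigma\to(0,1)$,*

$$2\pi\operatorname{Area}(M)\,h(g)\ge\int_\Sigma\Phi(N,p,p\circ P)\,d\mu.$$

*Equality holds for $p=u/(u+u^-)$.*

*Proof.* By (1.1), the left side equals $\int_\Sigma\log(N_{11}+N_{12}u)\,d\mu$. Add the bounded coboundary $(p\log u)\circ P-p\log u$ to the integrand. The Riccati equation gives

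$$u\circ P=\frac{N_{21}+N_{22}u}{N_{11}+N_{12}u},\qquad u^-=\frac{N_{21}+N_{11}\,u^-\circ P}{N_{22}+N_{12}\,u^-\circ P}.$$

By the first identity, the new integrand is the bracket in (5.1) at $z=u$. This proves the inequality.

If $p=u/(u+u^-)$, the two identities show that the derivative of the bracket with respect to $\log z$, at $z=u$, is $u/(u+u^-)-p=0$. So the minimum is attained there. ∎

## 6. Proof of Theorem 1.2

### 6.1. The two families

Choose a hyperbolic metric with a simple closed geodesic so short that it has an embedded collar of half-width $5$. For a suitable $L>0$, the metric on the collar is

$$dy^2+(\cosh y/\cosh2)^2\,d\theta^2,\qquad|y|\le5,\quad\theta\in\mathbb R/L\mathbb Z.$$

Replace $\cosh y/\cosh2$ by a smooth even function $f$ that agrees with it for $|y|\ge3$ and has the following properties:

- $f=1$ on $[-1,1]$;
- $f(1+\tau)=1+e^{-1/\tau}$ for small $\tau>0$;
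- $f''>0$ for $|y|>1$.

Such an $f$ exists because $f(3)>1$ and the tangent line at $y=3$ passes below the point $(1,1)$. The resulting metric $g_0$ has $k=f''/f$ in the collar and $k=1$ outside it. It satisfies the hypothesis of Lemma 5.1.

Let $g_\varepsilon$ be the metric with profile $f_\varepsilon=f+\varepsilon\psi$, where $\psi\in C_c^\infty(-3,3)$ is chosen as follows.

- In case (i), $\psi$ is odd and $\psi(y)=y$ for $|y|\le2$.
- In case (ii), $\psi$ is even, $\psi(y)=y^2$ for $|y|\le2$, and $\varepsilon\ge0$.

For small $|\varepsilon|$ the profile is convex, so $K\le0$. In case (i) the flat cylinder becomes part of a flat cone.

Let $p=u/(u+u^-)$, computed for $g_0$. We take $\Gamma=\{|y|=y_1\}$. By Lemma 5.1 and Fubini's theorem, we can choose $y_1\in(4,5)$ so that $\partial_\theta p\in L^2(\Sigma,\mu)$.

Almost every $g_\varepsilon$-geodesic meets $\Gamma$. Indeed, those that remain outside form a null set, by ergodicity of the original hyperbolic flow. Those that remain inside have $|c|=\min f_\varepsilon$, where $c=f_\varepsilon^2\dot\theta$ is the Clairaut constant.

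On the incoming or outgoing vectors of each boundary circle, $\mu=d\theta\,dc$. A geodesic entering at $y=\pm y_1$ crosses the collar if $|c|<\min f_\varepsilon$, and turns back if $|c|>\min f_\varepsilon$. In both cases the passage map has the form

$$(\theta,c)\mapsto(\theta+\Delta_\varepsilon^\pm(c),\,c).$$

Passages with $|c|\ge f(3)$ do not depend on $\varepsilon$. The *shear* $\sigma_\varepsilon^\pm=|\partial_c\Delta_\varepsilon^\pm|$ is even in $c$, and $\sigma_0^+=\sigma_0^-=:\sigma_0$. In case (i), reflection in $y$ gives $\sigma_\varepsilon^-=\sigma_{-\varepsilon}^+$. Put

$$E=1-|c|,\qquad\omega_0=\frac1{2\sup|\psi|},\qquad\varkappa(z)=\frac{\pi}{\sqrt2}\,\frac{z^{-3/2}}{\log^2z}.$$

**Lemma 6.1.** *The shear is bounded away from zero for $|c|\le f(3)$, and the following hold.*

(a) *We have $\sigma_0\sim2(2E)^{-3/2}$ as $E\downarrow0$, and $\sigma_0\sim\varkappa(|E|)$ as $E\uparrow0$.*

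(b) *Regard $\sigma^\pm_\varepsilon/\sigma_0$ as a function of $\omega=\varepsilon/|E|$, for $|\omega|\le\omega_0$. It converges in $C^2$ to $\frac12\int_{-1}^1(1+\omega\psi)^{-3/2}dy$ as $E\downarrow0$, and to $(1-\omega\psi(\pm1))^{-3/2}$ as $E\uparrow0$.*

(c) *For fixed $A$ and small $\varepsilon>0$, we have $\sigma_\varepsilon^\pm\ge\varkappa(\varepsilon)/C_A$ when $|E|\le A\varepsilon$.*

(d) *In case (i), let $E=\varepsilon x$ and $\varepsilon\downarrow0$. Then*

$$\begin{aligned}
(2\varepsilon)^{3/2}\sigma_\varepsilon^\pm&\to2\big((x-1)^{-1/2}-(x+1)^{-1/2}\big)&&\text{for }x>1,\\
\sigma_\varepsilon^\pm/\varkappa(\varepsilon)&\to(\mp1-x)^{-3/2}&&\text{for }x<\mp1,\\
\liminf\,(2\varepsilon)^{3/2}\sigma_\varepsilon^+&\ge4(1+x)^{-1/2}&&\text{for }|x|<1.
\end{aligned}$$

*Moreover, $\varepsilon^{3/2}\sigma_\varepsilon^\pm\ge1/C_A$ for $1+1/\log(1/\varepsilon)<x\le A$, and $\varepsilon^{3/2}\sigma_\varepsilon^+\ge1/C$ for $|x|<1$.*

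The proof is in Appendix B. Away from $E=0$, the shear is smooth in $(c,\varepsilon)$. So (a) and (b) imply that, for $|c|\le f(3)$ and small $|\varepsilon|\le\omega_0|E|$,

$$C^{-1}|E|^{-5/4}\le\sigma_0\le C|E|^{-3/2},\qquad|\partial_\varepsilon^j\log\sigma_\varepsilon^\pm|\le C|E|^{-j}\quad(j=1,2). \tag{6.1}$$

### 6.2. Reduction to the shear

Write $\mathcal H(\varepsilon)=2\pi\operatorname{Area}(g_\varepsilon)\,h(g_\varepsilon)$ and

$$D_\varepsilon=\log\sigma_\varepsilon^++\log\sigma_\varepsilon^--2\log\sigma_0.$$

**Lemma 6.2.** *There is $b\in\mathbb R$ such that*

$$\mathcal H(\varepsilon)-\mathcal H(0)\ge2L\int_0^{f(3)}D_\varepsilon\,dc+b\varepsilon+o(|\varepsilon|).$$

*Proof.* Apply Lemma 5.2 to $g_\varepsilon$, with the function $p$ of $g_0$. Equality holds at $\varepsilon=0$. Only the collar passages with $|c|\le f(3)$ contribute to the difference of the two integrals.

We first compute their Jacobi matrices. The normal component of the Killing field $\partial_\theta$ is $Y_0=f_\varepsilon\dot y$, and $Y_0'=f_\varepsilon'$. So a tangent vector $(\delta\theta,\delta c)$ to $\Sigma$ has Jacobi data

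$$(Y,Y')=(Y_0\,\delta\theta,\ Y_0'\,\delta\theta+\delta c/Y_0).$$

Under a passage, $\delta\theta$ increases by $\partial_c\Delta_\varepsilon^\pm\,\delta c$. By (B.1) and (B.2), $\partial_c\Delta_\varepsilon^\pm$ is positive for crossing geodesics and negative for turning ones. With $\alpha=\sqrt{f(y_1)^2-c^2}$ and $\beta=f'(y_1)$, we obtain

$$N=\sigma_\varepsilon^\pm B+B_0,\qquad B=\begin{pmatrix}\alpha\\ \beta\end{pmatrix}\begin{pmatrix}\beta&\alpha\end{pmatrix}.$$

The matrix $B_0$ is bounded, and depends only on $c$ and on whether the geodesic crosses or turns. The entries of $N$ are bounded below, since the passage traverses part of the hyperbolic zone $3\le|y|\le4$ of length at least $1$. Thus $N/\sigma_\varepsilon^\pm$ stays in a compact set of positive matrices.

By homogeneity of $\Phi$, the passages with a given $c$ contribute $L\log(\sigma_\varepsilon^+\sigma_\varepsilon^-)+Q_\varepsilon(c)$, where

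$$Q_\varepsilon(c)=\sum_\pm\int\Phi\big(B+B_0/\sigma_\varepsilon^\pm,\ p_{\rm in}(\theta),\ p_{\rm out}(\theta+\Delta_\varepsilon^\pm)\big)\,d\theta.$$

Here $p_{\rm in}$ and $p_{\rm out}$ are the restrictions of $p$ to the circles of entry and exit vectors. It suffices to prove that $\int(Q_\varepsilon-Q_0)\,dc=b\varepsilon+o(|\varepsilon|)$.

If $B_0$ is omitted from $Q_\varepsilon$, the resulting expression is independent of $\varepsilon$. This is because $B$ has rank one and each exit circle occurs exactly once in the sum. Including $B_0$ changes $\Phi$, and its derivative in $p'$, by $O(1/\sigma_\varepsilon^\pm)$. By Lemma 6.1(a) and (c), the range $|E|\le|\varepsilon|/\omega_0$ therefore contributes $o(|\varepsilon|)$.

In the remaining range, the type of the passage is the same for $g_\varepsilon$ and $g_0$. The shifts agree at $c=0$ and at $|c|=f(3)$. Integrating (6.1) from these points gives $|\Delta_\varepsilon^\pm-\Delta_0^\pm|\le C|\varepsilon||E|^{-3/2}$. Let $V(c)$ be the sum of the norms $\|\partial_\theta p_{\rm out}\|_{L^2(d\theta)}$ over the two exit circles. Then

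$$|Q_\varepsilon-Q_0|\le C\sum_\pm\Big(\Big|\frac1{\sigma_\varepsilon^\pm}-\frac1{\sigma_0}\Big|+\frac{|\Delta_\varepsilon^\pm-\Delta_0^\pm|}{\sigma_0}V\Big)\le C|\varepsilon|\big(1+|E|^{-1/4}V\big).$$

The last factor is integrable, because $V\in L^2(dc)$. For almost every $c$, the function $Q_\varepsilon(c)$ is differentiable at $\varepsilon=0$, since translation of an $H^1$ function is differentiable in $L^2$. Dominated convergence completes the proof. ∎

### 6.3. Case (i)

Here the area is constant and $D_{-\varepsilon}=D_\varepsilon$. By Lemma 6.2, it is enough to show that

$$\liminf_{\varepsilon\downarrow0}\frac1\varepsilon\int_0^{f(3)}D_\varepsilon\,dc\ge2\log2-1>0. \tag{6.2}$$

Substitute $E=\varepsilon x$ and fix $A>1/\omega_0$. The function $D_\varepsilon$ is a symmetric second difference of $\log\sigma_\varepsilon^+$ in $\varepsilon$. Hence (6.1) gives $|D_\varepsilon|\le Cx^{-2}$ for $|x|\ge A$. This range contributes $O(1/A)$ to (6.2).

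For $|x|\le A$, put $\lambda=\log\big((2\varepsilon)^{3/2}\varkappa(\varepsilon)\big)=O(\log\log(1/\varepsilon))$, and define

$$a^\pm=\log\big((2\varepsilon)^{3/2}\sigma_\varepsilon^\pm\big)-\lambda\mathbf 1_{\{x<\mp1\}},\qquad a^0=\log\big((2\varepsilon)^{3/2}\sigma_0\big)-\lambda\mathbf 1_{\{x<0\}}.$$

The multiples of $\lambda$ cancel after integration, so

$$\int_{-A}^AD_\varepsilon\,dx=\int_{-A}^A(a^++a^--2a^0)\,dx.$$

By Lemma 6.1(a), $a^0$ converges to $\log(2x^{-3/2})$ for $x>0$, and to $-\frac32\log|x|$ for $x<0$. It is dominated by $C_A(1+|\log|x||)$.

By Lemma 6.1(c) and (d), $a^\pm\ge-C_A$ outside the interval $[1,1+1/\log(1/\varepsilon)]$. On that interval $a^\pm\ge-C_A-|\lambda|$, and this lower bound has integral $o(1)$. So Fatou's lemma applies to $a^\pm$.

The ranges $x<\mp1$ for $a^\pm$ and $x<0$ for $a^0$ together contribute at least

$$-\frac32\Big(\int_0^{A-1}+\int_0^{A+1}-2\int_0^A\Big)\log x\,dx=O(1/A).$$

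Letting $A\to\infty$, we find that the left side of (6.2) is at least $I_1+I_2+I_3$, where

$$\begin{aligned}
I_1&=2\int_1^\infty\log\Big(x^{3/2}\big((x-1)^{-1/2}-(x+1)^{-1/2}\big)\Big)dx,\\
I_2&=\int_{-1}^1\log\big(4(1+x)^{-1/2}\big)\,dx=3\log2+1,\\
I_3&=-2\int_0^1\log(2x^{-3/2})\,dx=-2\log2-3.
\end{aligned}$$

Finally,

$$I_1=-\int_1^\infty\log(1-x^{-2})\,dx-\int_1^\infty\log\frac{x+\sqrt{x^2-1}}{2x}\,dx=2\log2+(1-\log2).$$

The sum is $2\log2-1$, which proves (6.2).

### 6.4. Case (ii)

We split the integral of $D_\varepsilon$ into three ranges, using a small fixed $\delta>0$.

- By (6.1), the range $|E|\ge\delta$ contributes $O_\delta(\varepsilon)$.
- By Lemma 6.1(c) and the bound $\sigma_0\le C|E|^{-3/2}$, the range $|E|\le\varepsilon/\omega_0$ contributes at least $-C\varepsilon\log\log(1/\varepsilon)$.
- In the remaining range, Lemma 6.1(b) gives, with $\omega=\varepsilon/|E|$,
$$D_\varepsilon=\begin{cases}(3+o(1))\,\omega+O(\omega^2),&E<0,\\(-1+o(1))\,\omega+O(\omega^2),&E>0,\end{cases}$$
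where $o(1)$ tends to zero with $\delta$.

Integrating, and letting first $\varepsilon$ and then $\delta$ tend to zero, we get

$$\liminf_{\varepsilon\downarrow0}\frac1{\varepsilon\log(1/\varepsilon)}\int_0^{f(3)}D_\varepsilon\,dc\ge2.$$

The area changes by $O(\varepsilon)$, so Lemma 6.2 gives (ii). This proves Theorem 1.2. ∎

## Appendix A. Proof of Lemma 4.1

We smooth the identity map by the centre of mass method [Kar]. We use John's theorem [Jo]: a $C^1$ map from a Euclidean ball of radius $R$ to $\mathbb R^n$, whose differential is everywhere within a small distance $\delta$ of $O(n)$, is uniformly within $C(n)R\delta$ of a Euclidean isometry.

Lift $G_0=g_\varepsilon/\varepsilon$ and $G_1=g'_\varepsilon/\varepsilon$ to the universal cover. They are $C\varepsilon$-close, and (4.1) gives $|\nabla^k\mathrm{Rm}|\le C_k\varepsilon$ for both.

Unit balls of the lifts of $g$ and $g'$ have at least Euclidean volume. A two-sided curvature bound and a lower bound on the volumes of unit balls imply a lower bound on the injectivity radius [CGT]. So the lifts of $g_\varepsilon$ and $g'_\varepsilon$ have injectivity radius at least $1/C$, and that of $G_i$ is at least $\varepsilon^{-1/2}/C$. In normal coordinates on balls of any fixed radius, $G_i$ and its squared distance $d_i^2$ are therefore Euclidean up to $O(\varepsilon)$ in every $C^k$ norm.

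Fix a smooth function $\phi\ge0$ supported in $(-1,1)$ with $\phi(0)>0$, and set

$$W(x,z)=\int\phi\big(d_0(x,y)^2\big)\,d_1(z,y)^2\,d\mathrm{vol}_0(y).$$

Every minimizer of $W(x,\cdot)$ lies within $G_1$-distance $5$ of $x$.

Around a given point, use $G_0$-normal coordinates for $x$ and $y$, and $G_1$-normal coordinates for $z$. By John's theorem, after an orthogonal change of coordinates, the transition map is $\mathrm{id}+O(\varepsilon)$ uniformly on the ball of radius $20$. This map is applied only to the integration variable $y$. Hence, for constants $c_1,c_2>0$,

$$W(x,z)=c_1|z-x|^2+c_2+O(\varepsilon)\quad\text{in }C^k(\{|x|\le1,\ |z|\le10\}),$$

for every $k$. So the minimizer $z=\Theta(x)$ is unique. By the implicit function theorem, $\Theta=\mathrm{id}+O(\varepsilon)$ in $C^k$ in these coordinates. It follows that $\Theta^*G_1-G_0=O(\varepsilon)$ in $C^k$.

The map $\Theta$ commutes with deck transformations. It descends to a local diffeomorphism of $M$ that induces an isomorphism on $\pi_1$, and hence to a diffeomorphism.

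Put $\bar G_\tau=(1-\tau)G_0+\tau\,\Theta^*G_1$ for $0\le\tau\le1$. Curvature is a smooth function of the $2$-jet of the metric, so

$$\mathrm{Rm}(\bar G_\tau)=(1-\tau)\,\mathrm{Rm}(G_0)+\tau\,\mathrm{Rm}(\Theta^*G_1)+O(\varepsilon^2).$$

By (4.1), both endpoint metrics have sectional curvature in $[-\varepsilon-C\varepsilon^2,\,C\varepsilon^2]$. The same then holds for $\bar G_\tau$, with a larger $C$. Also $|\nabla\mathrm{Rm}(\bar G_\tau)|\le C\varepsilon$. Scaling back, $\bar g_s=\varepsilon\bar G_{s/\varepsilon}$ has the required properties. ∎

## Appendix B. Proof of Lemma 6.1

We may assume $c\ge0$. Along a geodesic, $|d\theta/dy|=c/(f_\varepsilon\sqrt{f_\varepsilon^2-c^2})$.

**Step 1: crossing geodesics.** Differentiation in $c$ gives

$$\partial_c\Delta_\varepsilon^\pm=\int_{-y_1}^{y_1}\frac{f_\varepsilon\,dy}{(f_\varepsilon^2-c^2)^{3/2}}. \tag{B.1}$$

This is bounded away from zero. For $\varepsilon=\omega E$ with $E>0$ and $|\omega|\le\omega_0$, we have

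$$(f_\varepsilon-c)/E=1+\omega\psi+(f-1)/E\ge\tfrac12.$$

As $E\downarrow0$, this tends to infinity for $|y|>1$. Dominated convergence, applied also to the derivatives in $\omega$, proves (a) and (b) for $E>0$.

Restricting (B.1) to $[-1,1]$ gives $\sigma_\varepsilon^\pm\ge\varepsilon^{-3/2}/C_A$ for crossing geodesics with $|E|\le A\varepsilon$. This proves (c) for them.

In case (i) with $\varepsilon>0$, we have

$$1-\varepsilon-\varepsilon/\log(1/\varepsilon)\le\min f_\varepsilon\le1-\varepsilon,$$

because $e^{-1/\tau}\ge\varepsilon$ for $\tau\ge1/\log(1/\varepsilon)$. So geodesics cross when $x>1+1/\log(1/\varepsilon)$ and turn when $x<1$. For fixed $x>1$, dominated convergence gives

$$(2\varepsilon)^{3/2}\sigma_\varepsilon^\pm\to\int_{-1}^1(x+y)^{-3/2}\,dy.$$

This proves the assertions of (d) for $x>1$.

**Step 2: turning geodesics.** We treat entry at $y=y_1$; the other side is analogous. Use the radius $\varrho=f_\varepsilon(y)$ as a variable along the geodesic. Put $q(\varrho)=1/f_\varepsilon'(y)$ and $\varrho_1=f(y_1)$. By convexity, $q'\le0$. The substitution $\varrho=c\sec\vartheta$ gives

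$$\Delta_\varepsilon^+=2\int_0^{\arccos(c/\varrho_1)}q(c\sec\vartheta)\,d\vartheta.$$

Differentiating in $c$,

$$-\partial_c\Delta_\varepsilon^+=2\int_c^{\varrho_1}\frac{-q'(\varrho)\,d\varrho}{\sqrt{\varrho^2-c^2}}+\frac{2q(\varrho_1)}{\sqrt{\varrho_1^2-c^2}}. \tag{B.2}$$

This is also bounded away from zero.

**Step 3: the edge of the cylinder.** Write $\varrho=f_\varepsilon(1)+z$. We claim that, for fixed $A$, the function $q$ extends holomorphically to small $z$ with $|\arg z|\le\pi/4$ and complex $\varepsilon$ with $|\varepsilon|\le A|z|$. Moreover, uniformly in this region as $z\to0$,

$$q=\frac{1+o(1)}{z\log^2z},\qquad-q'=\frac{1+o(1)}{z^2\log^2z}. \tag{B.3}$$

To see this, put $y=1+\tau(\rho)$ with $\tau(\rho)=1/\log(1/\rho)$. Then

$$z=\rho+\varepsilon\big(\psi(1+\tau(\rho))-\psi(1)\big).$$

Since $\psi$ is a polynomial near $1$, the right side is holomorphic for small $\rho$ in the right half-plane. For $|\arg z|\le\pi/3$ and $|\varepsilon|\le2A|z|$, its second term is $o(|z|)$ on the disc $|\rho-z|\le|z|/4$. Rouché's theorem gives a holomorphic solution $\rho=z(1+o(1))$.

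In the smaller region, Cauchy's estimates give $\rho_z=1+o(1)$ and $\rho_{zz}=o(1/|z|)$. Now (B.3) follows from $q=\tau'(\rho)\rho_z$ and $\tau'(\rho)=1/(\rho\log^2\rho)$.

**Step 4: conclusion.** Put $z_0=c-f_\varepsilon(1)$, and suppose that $z_0$ lies in the region of Step 3. For a small fixed $\zeta_0>0$, (B.2) reads

$$\sigma_\varepsilon^+=2\int_0^{\zeta_0}\frac{-q'(c+\zeta)\,d\zeta}{\sqrt{\zeta(2c+\zeta)}}+S(c,\varepsilon),$$

where $S$ is smooth near $(1,0)$. The first term is holomorphic in $\varepsilon$. By (B.3), dominated convergence and the identity $\int_0^\infty(z_0+\zeta)^{-2}\zeta^{-1/2}d\zeta=\frac\pi2z_0^{-3/2}$, it equals $(1+o(1))\varkappa(z_0)$ as $z_0\to0$.

Take $z_0=|E|(1-\omega\psi(1))$ with complex $|\omega|\le2\omega_0\le\frac12$. This proves (a) and (b) for $E<0$, with Cauchy's estimates giving convergence of the derivatives. Taking $z_0=\varepsilon(-1-x)$, or $z_0=\varepsilon(1-x)$ on the other side, gives the second limit in (d).

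To prove (c) for turning geodesics, restrict the integral in (B.2) to $(A+2)\varepsilon\le z\le2(A+2)\varepsilon$ and use (B.3).

Finally, consider case (i) with $|x|<1$, and fix $\delta>0$. Restrict (B.2) to $0\le z\le\delta\varepsilon$. On this interval $q$ decreases from $1/\varepsilon$ to $o(1/\varepsilon)$. Therefore

$$\sigma_\varepsilon^+\ge\frac{2+o(1)}{\varepsilon\sqrt{2\varepsilon(1+x+\delta)}},$$

uniformly in $x$. Since $\delta$ is arbitrary, the remaining assertions of (d) follow. ∎

## Appendix C. Proof of Remark 1.4

We concentrate the curvature in small discs. This way of lowering the entropy is used in [EK].

Let $g$ be hyperbolic. Take a maximal $\delta$-separated set $\{x_i\}$, with Voronoi cells $V_i$. Choose a smooth function $0\le\kappa\le C\delta^{-4}$, supported in the discs $B(x_i,\delta^3)$, such that $\int_{V_i}(\kappa-1)=0$ for every $i$. Let $\rho$ be the solution of $\Delta\rho=\kappa-1$ with mean zero. The metric $e^{2\rho}g$ has curvature $-e^{-2\rho}\kappa\le0$.

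At distance $d$ from its pole, the Green function of $\Delta$ is $O(1+|\log d|)$ and its gradient is $O(1/d)$. The boundedly many cells within distance $10\delta$ of $x$ thus contribute $O(\delta^2\log(1/\delta))$ to $\rho(x)$. By cancellation on each cell, the others contribute $O(\delta)$ in total. Hence $\|\rho\|_\infty\le C\delta$.

Now work in the metric $e^{2\rho}g$. The discs have total area and total perimeter $O(\delta)$. By the flux formula, the vectors whose backward orbit meets a disc within time $T\ge1$ have measure $O(T\delta)$. For all other vectors, the Riccati equation gives $u\le1/T$. The Riccati equation and the Gauss–Bonnet theorem also give $\int u^2dm=-\int K\,dm\le C$. By the Cauchy–Schwarz inequality,

$$h(e^{2\rho}g)\le T^{-1}+C(T\delta)^{1/2}.$$

With $T=\delta^{-1/3}$, the right side tends to zero as $\delta\to0$. ∎
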